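\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\CM}{\mathsf H}
\newcommand{\K}{\mathsf K}
\newcommand{\m}{\mathrm m}
\newcommand{\vv}{\mathbf v}
\newcommand{\Diff}{\mathrm{Diff}_+(S^1)}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\norm}[1]{\Vert#1\Vert}

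\title[Highest and lowest weight tensor products]{Highest and Lowest Weight Tensor Products of $\Diff$ and Multiplicative Chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi_{c,h}$ be the unitary highest weight representation of $\Diff$ with central charge $c$ and weight $h$. We show that $\pi_{c,h}\otimes\overline{\pi_{c',h'}}$ need not be irreducible and need not determine its factors. Its commutant is infinite-dimensional whenever $c,c'>14$ and $h,h'\geq 3/8$.

For $c=c'>13$ and $h,h'\geq(c-1)/24$, we identify the tensor product with a quasi-regular representation that depends only on $c$ and $h-h'$. This extends the Berezin--Repka formula for $SL_2(\R)$. The role of Haar measure is played by the law of the circle homeomorphism defined by Gaussian multiplicative chaos, which we prove to be quasi-invariant under composition with diffeomorphisms on both sides.
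\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and Motivation}

The group $\Diff$ has two basic families of irreducible projective unitary representations: the \textbf{highest weight representations} $\pi_{c,h}$ \cite{Seg81,GW85} and their complex conjugates, the \textbf{lowest weight representations}. The tensor product of two members of the same family is a direct sum of members of that family. For opposite families the generator of rotations is unbounded in both directions, and weight theory does not decompose
\begin{equation}
\Pi(c,h;c',h'):=\pi_{c,h}\otimes\overline{\pi_{c',h'}}.
\end{equation}
These are the representations by which reparametrizations of the spatial circle act in two-dimensional conformal field theory. The diagonal case $\Pi(c,h;c,h)$ is the conjugation action on Hilbert--Schmidt operators.

For the M\"obius group the decomposition is classical. Let $S$ be the universal cover of $PSL_2(\R)$, let $R\cong\R$ be the subgroup covering the rotations, and let $D_h$ be the irreducible representation of lowest energy $h$. The \textbf{Berezin--Repka formula} \cite{Bz75,Rep78} says that, for discrete series,
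\begin{equation}\label{eq:repka}
D_h\otimes\overline{D_{h'}}\;\cong\; I_{h-h'},\qquad I_j:=\mathrm{Ind}_R^S\,e^{ij\theta}.
\end{equation}
For $h=h'$ it remains valid down to $h=1/4$; see \cite{Ner02}. The tensor product is therefore reducible, and it remembers only $h-h'$.

For $\Diff$ this leads to two questions.
\begin{enumerate}
\item Is $\Pi(c,h;c',h')$ always irreducible?
\item Does it determine its two factors?
\end{enumerate}
We have not found an answer to either in the literature. The right side of \eqref{eq:repka} uses Haar measure, which $\Diff$ lacks, and the analogy with $S$ can be misleading. For instance, the regular representations built from Wiener measure on $C^1$ diffeomorphisms become irreducible once a character of the rotation group is fixed \cite{Kos94}.

\medskip

We answer both questions in the negative, by proving an analogue of \eqref{eq:repka}. It uses a rougher measure, the law of the \textbf{chaos homeomorphism} of Astala, Jones, Kupiainen and Saksman \cite{AJKS11}.

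We start from the bosonic realization of highest weight representations and from quasi-invariant Gaussian measures, due to Segal \cite{Seg81} and Neretin \cite{Ner94}; see also \cite{Ner16}. The same Gaussian space, with a chaos measure as potential, underlies Liouville theory \cite{BGKRV24}. There the exponential of the field has scaling dimension two. Here we give it dimension one, so that its integral along the circle is invariant under reparametrization. Integrals of dimension one fields are familiar sources of intertwiners, as screening charges \cite{DF84}.

\subsection{Main Results}

Let $\G$ be the universal cover of $\Diff$. It consists of the increasing diffeomorphisms of $\R$ that commute with $x\mapsto x+2\pi$. Each $c>13$ determines a unique $\gamma\in(0,\sqrt2)$ by
\begin{equation}\label{eq:param}
c=1+6Q^2,\qquad Q=\frac1\gamma+\frac\gamma2 .
\end{equation}
We put
\begin{equation}
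h_*(c)=\frac14+\frac{\gamma^2}{16}\in\Bigl(\frac14,\frac38\Bigr).
\end{equation}

\subsubsection{A two-sided quasi-invariant measure}

Let $\PP$ be the law of the random distribution
\begin{equation}\label{eq:field}
\varphi(x)=\sum_{n\geq1}\frac{a_n\cos nx+b_n\sin nx}{\sqrt n},
\end{equation}
where the $a_n,b_n$ are independent standard Gaussians. Let $\mu_\varphi$ be its chaos measure, the renormalization of $e^{\gamma\varphi}dx$. The chaos homeomorphism is
\[
t_\varphi(x)=\frac{2\pi}{\mu_\varphi([0,2\pi])}\int_0^xd\mu_\varphi .
\]

\begin{theorem}\label{thm:measure}
Let $0<\gamma<\sqrt2$. The image of $d\theta\otimes\PP$ under $(\theta,\varphi)\mapsto\theta+t_\varphi$ is quasi-invariant under $t\mapsto f\circ t\circ g$ for all $f,g\in\G$.
\end{theorem}

Quasi-invariance under $t\mapsto t\circ g$ is known. It comes from an affine transformation of $\varphi$, and Fan and Sung \cite{FS25} prove it for all Weil--Petersson $g$. They also obtain two-sided quasi-invariance for SLE weldings, which are built from two independent chaos homeomorphisms. The new part of Theorem \ref{thm:measure} is $t\mapsto f\circ t$, a nonlinear transformation of $\varphi$.

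\subsubsection{The Berezin--Repka formula for $\Diff$}

Precomposition acts on functions of the form $e^{ij\theta}F(\varphi)$. This defines the \textbf{quasi-regular representation} $\rho_j$ of $\G$ on $L^2(\PP)$; see Definition \ref{def:rho}. It depends only on $c$ and $j\in\R$.

\begin{theorem}[Berezin--Repka formula]\label{thm:repka}
Let $c>13$. Suppose that $h,h'\geq(c-1)/24$, or that $h=h'>h_*(c)$. Then there is a unitary equivalence
\begin{equation}
\Pi(c,h;c,h')\;\cong\;\rho_{h-h'}.
\end{equation}
\end{theorem}

This answers the second question. The central charge can still be recovered (Proposition \ref{prop:invariants}), so we obtain a classification on the diagonal.

\begin{corollary}
Let $c_i>13$ and $h_i>h_*(c_i)$ for $i=1,2$. The conjugation representations on the Hilbert--Schmidt operators of $\pi_{c_1,h_1}$ and of $\pi_{c_2,h_2}$ are equivalent if and only if $c_1=c_2$.
\end{corollary}

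\subsubsection{Reducibility}

Postcomposition commutes with precomposition. This supplies operators in the commutant and answers the first question.

\begin{theorem}\label{thm:reducible}
The commutant of $\Pi(c,h;c',h')$ is infinite-dimensional in the following cases.
\begin{enumerate}
\item $c=c'$, and the hypotheses of Theorem \ref{thm:repka} hold.
\item $c,c'\geq c_0+1$ and $h,h'>h_*(c_0)$ for some $c_0>13$.
\end{enumerate}
In particular, $\Pi(c,h;c',h')$ is reducible for all $c,c'>14$ and $h,h'\geq3/8$.
\end{theorem}

\begin{remark}
Some restriction on the weights is necessary, since $\Pi(c,0;c',0)$ is irreducible (Proposition \ref{prop:vacuum}). As $c\to\infty$, the bound $h_*(c)$ tends to the threshold $1/4$ of \eqref{eq:repka}. We do not determine the whole set of reducible parameters; Subsection \ref{subsec:further} lists what remains.
\end{remark}

\noindent\textbf{Organization of the paper.}
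Section \ref{sec:reps} treats general properties of the tensor products and their Gaussian model. Section \ref{sec:chaos} proves Theorem \ref{thm:measure}. Section \ref{sec:repka} proves Theorem \ref{thm:repka}, and Section \ref{sec:commutant} proves Theorem \ref{thm:reducible}.

\section{Highest Weight Representations and the Gaussian Model}\label{sec:reps}

We realize the tensor products on a space of functions of the field \eqref{eq:field}.

{\bf Outline of the section.}
Subsection \ref{subsec:vir} recalls the representation theory we use. Subsection \ref{subsec:general} gives three general facts about the tensor products. Subsection \ref{subsec:gauss} describes the Gaussian model.

\subsubsection*{\textbf{Conventions and Notations}}
Put $\TT=\R/2\pi\Z$. For a distribution $u=\sum u_ne^{inx}$ we write $\m(u)=u_0$ and $[u]=u-\m(u)$. Sobolev spaces on $\TT$ are denoted by $H^r$. Inner products are linear in the second variable. We regard $S$ as a subgroup of $\G$, so that $R$ is the group of translations.

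The measure $\PP$ lives on the space $W$ of real mean-zero elements of $H^{-1}$. Its Cameron--Martin space is
\[
\CM=W\cap H^{1/2},\qquad \norm{u}_{\CM}^2=4\sum_{n>0}n|u_n|^2.
\]
An almost everywhere invertible map $\tau$ of $W$ is \emph{nonsingular} if it preserves the measure class of $\PP$. It then defines a unitary operator
\[
\K[\tau]F=\Bigl(\frac{d(\PP\circ\tau)}{d\PP}\Bigr)^{1/2}F\circ\tau ,
\]
and $\K[\tau_1]\K[\tau_2]=\K[\tau_2\circ\tau_1]$.

\subsection{Virasoro Modules and Their Integration}\label{subsec:vir}

For $c\geq1$ and $h\geq0$, let $V_{c,h}$ be the irreducible module for
\[
[L_m,L_n]=(m-n)L_{m+n}+\frac c{12}(m^3-m)\delta_{m+n,0}
\]
generated by a unit vector $v_{c,h}$ with $L_0v_{c,h}=hv_{c,h}$ and $L_nv_{c,h}=0$ for $n>0$. It is unitary. For $c>1$ and $h>0$ it equals the Verma module \cite{KR87}. We denote its completion by $\HH_{c,h}$.

We use the following integration theorem \cite{GW85,TL99,NS15}. For real $f\in C^\infty(\TT)$, the operator $T(f)=\sum f_nL_n$ is essentially self-adjoint on $V_{c,h}$. The group $e^{isT(f)}$ preserves the space $\HH^\infty$ of smooth vectors for $L_0$ and has smooth orbits in it. These groups integrate to a unitary representation of the Virasoro group, a central extension of $\G$ by $\R$. The central $\R$ acts by a character depending only on $c$. The resulting projective representation of $\G$ is $\pi_{c,h}$.

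When $c=c'$ the characters cancel. Then $\Pi=\Pi(c,h;c,h')$ is a true representation of $\G$, with
\[
\Pi(\Exp f)=e^{iT(f)}\otimes\overline{e^{iT(f)}} .
\]
The group $\Diff$ is simple (see \cite{Mil84}), and the kernel of $\G\to\Diff$ lies in the perfect group $S$. Hence $\G$ is perfect and is generated by exponentials.

Finally, $v_{c_0,h_0}\otimes v_{c_1,h_1}$ generates a unitary highest weight module. This gives an equivariant isometric embedding
\begin{equation}\label{eq:cartan}
\HH_{c_0+c_1,\,h_0+h_1}\subset\HH_{c_0,h_0}\otimes\HH_{c_1,h_1}.
\end{equation}

\subsection{First Properties of the Tensor Product}\label{subsec:general}

\begin{lemma}\label{lem:cyclic}
Let $V,V'$ be Virasoro modules generated by $L_0$-eigenvectors $v,v'$ that are killed by $L_n$ for $n>0$. Then $v\otimes v'$ generates $V\otimes V'$ under the operators
\[
\LL_n=L_n\otimes1-1\otimes L_{-n}.
\]
In particular $\vv=v_{c,h}\otimes\overline{v_{c',h'}}$ is cyclic for $\Pi(c,h;c',h')$.
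\end{lemma}

\begin{proof}
For $n>0$ we have $\LL_{-n}(a\otimes v')=L_{-n}a\otimes v'$, so the submodule contains $V\otimes v'$. The identity
\[
a\otimes L_{-n}b=L_na\otimes b-\LL_n(a\otimes b)
\]
gives the rest, by induction on the level of $b$. The last assertion follows because, for a real trigonometric polynomial $f$, the generator of $e^{isT(f)}\otimes\overline{e^{isT(f)}}$ acts on $V_{c,h}\otimes\overline{V_{c',h'}}$ as $\sum f_n\LL_n$.
\end{proof}

\begin{proposition}\label{prop:vacuum}
The representation $\Pi(c,0;c',0)$ is irreducible.
\end{proposition}

\begin{proof}
Let $A$ lie in the commutant. Then $A\vv$ is $S$-invariant, so it is a Hilbert--Schmidt operator $Z:\HH_{c',0}\to\HH_{c,0}$ commuting with $S$. The eigenspaces of $Z^*Z$ and $ZZ^*$ with nonzero eigenvalue are finite-dimensional unitary representations of $S$. They are therefore trivial and lie in $\ker L_0$. Thus $A\vv\in\CC\vv$, and $A$ is scalar by Lemma \ref{lem:cyclic}.
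\end{proof}

\begin{proposition}\label{prop:invariants}
The equivalence class of $\Pi(c,h;c,h')$ determines $c$, and it determines $h-h'$ modulo $\Z$.
\end{proposition}

\begin{proof}
Translation by $2\pi$ acts by $e^{2\pi i(h-h')}$. To recover $c$, put $f^{(n)}=2n^{-3/2}\cos nx$. Let $\xi\in V_{c,h}$ be a unit vector with $L_0\xi=E\xi$. For large $n$ it is a lowest energy vector for the copy of $\mathfrak{sl}_2$ generated by $L_{\pm n}/n$, with weight $\lambda_n=\frac En+\frac c{24}(n-\frac1n)$. Hence
\[
\langle\xi,e^{iT(f^{(n)})}\xi\rangle=(\cosh n^{-1/2})^{-2\lambda_n}\longrightarrow e^{-c/24}.
\]
Matrix coefficients between two different eigenspaces of $L_0$ vanish for large $n$, because $T(f^{(n)})$ commutes with rotation by $2\pi/n$. So $e^{iT(f^{(n)})}\to e^{-c/24}$ weakly, and $\Pi(\Exp f^{(n)})\to e^{-c/12}$ weakly.
\end{proof}

\subsection{The Gaussian Model}\label{subsec:gauss}

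From now on $c>13$, and $Q,\gamma$ are given by \eqref{eq:param}. For $w\in\R$, the group $\G$ acts on the right on real distributions by
\begin{equation}\label{eq:action}
\psi\cdot_wg=\psi\circ g+Q\log g'+w(g-x).
\end{equation}
It acts on $W$ by $\alpha_g^w\varphi=[\varphi\cdot_wg]$. The next proposition is a form of the constructions in \cite{Seg81,Ner94}. We include a proof to fix the normalizations.

\begin{proposition}\label{prop:model}
The maps $\alpha_g^w$ are nonsingular. For $w,k\in\R$, the formula
\begin{equation}
U^{w,k}(g)=e^{ik\,\m(\varphi\cdot_wg)}\,\K[\alpha_g^w]
\end{equation}
defines a representation of $\G$ on $L^2(\PP)$. It is equivalent to $\Pi(c,h;c,h')$, where
\begin{equation}\label{eq:weights}
h=\frac{Q^2+(w+k)^2}4,\qquad h'=\frac{Q^2+(w-k)^2}4 .
\end{equation}
The equivalence sends $\vv$ to the function $1$.
\end{proposition}

Note that $Q^2/4=(c-1)/24$ and $h-h'=wk$. Every pair $h,h'\geq(c-1)/24$ has the form \eqref{eq:weights}.

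\begin{proof}
Let $\mathcal F_p$ be the Fock space of $[J_m,J_n]=m\delta_{m+n,0}$, with $J_n^*=J_{-n}$ and $J_0=p\in\R$. Put $\beta=Q/\sqrt2$. The operators
\begin{equation}\label{eq:fock}
L_n=\frac12\sum_l:\!J_{n-l}J_l\!:+\,i\beta nJ_n+\frac{\beta^2}2\delta_{n,0}
\end{equation}
define a unitary Virasoro module with central charge $1+12\beta^2=c$, whose vacuum has weight $(p^2+\beta^2)/2$ \cite{KR87}. The corresponding Verma module is irreducible and has the same graded dimension. So $\mathcal F_p=\HH_{c,(p^2+\beta^2)/2}$.

For real smooth $u$ put $J(u)=\sum u_nJ_n$, which is essentially self-adjoint on $\HH^\infty$. We have
\[
[J(u),J(v)]=-i\,\m(u'v),\qquad i[T(f),J(u)]=-J(fu')+\beta\,\m(f''u).
\]
Differentiate $e^{-isT(f)}J(u\circ\Exp(-sf))e^{isT(f)}$ on $\HH^\infty$. This gives, first for exponentials and then for all $g\in\G$,
\begin{equation}\label{eq:covariance}
\pi(g)J(u)\pi(g)^*=J(u\circ g^{-1})+\beta\,\m\bigl(u\,(\log g')'\bigr).
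\end{equation}

Take $p=(w+k)/\sqrt2$ and $p'=(w-k)/\sqrt2$. On $\mathcal F_p\otimes\overline{\mathcal F_{p'}}$ set
\[
X(u)=\frac{J(u)\otimes1+1\otimes\overline{J(u)}}{\sqrt2},\qquad
Y(u)=\frac{J(u)\otimes1-1\otimes\overline{J(u)}}{\sqrt2}.
\]
Each of these two families is commutative, and $[Y(u),X(v)]=-i\,\m(u'v)$. In the vacuum, $X(u)$ and $Y(u)$ both have variance $\sum_{n>0}n|u_n|^2$, and the symmetrized covariance of $X$ with $Y$ is zero. The Schr\"odinger realization therefore identifies $\mathcal F_p\otimes\overline{\mathcal F_{p'}}$ with $L^2(\PP)$ so that $\vv=1$ and
\[
X(u)=\m\bigl((\varphi'+w)u\bigr),\qquad e^{iY(u)}=e^{ik\,\m(u)}\,\K\bigl[\varphi\mapsto\varphi+[u]\bigr].
\]
This identification involves only the nonzero modes, so it is independent of $w$ and $k$. It sends the algebraic tensor product to the space $\mathcal P$ of polynomials in the Fourier coefficients of $\varphi$.

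By \eqref{eq:covariance}, conjugation by $\Pi(g)$ sends the function $X(u)$ to $X(u)\circ\alpha_g^w$, and sends $Y(u)$ to $Y(u\circ g^{-1})$. The first fact gives $(\alpha_g^w)_*\PP=|\Pi(g)^*1|^2\,\PP$. Applied to $g$ and $g^{-1}$, this proves nonsingularity.

Extend a function $F$ on $W$ to distributions of arbitrary mean by
\begin{equation}\label{eq:extend}
\widetilde F(\psi)=e^{ik\,\m(\psi)}F([\psi]).
\end{equation}
Apart from the density factors, $U^{w,k}(g)$ and $e^{iY(u)}$ are the substitutions $\psi\mapsto\psi\cdot_wg$ and $\psi\mapsto\psi+u$ in $\widetilde F$. Hence $U^{w,k}$ is a representation. Since
\[
\psi\cdot_wg+u=(\psi+u\circ g^{-1})\cdot_wg,
\]
it conjugates the Weyl operators $e^{iX(u)},e^{iY(u)}$ exactly as $\Pi$ does. These operators act irreducibly, so $U^{w,k}$ and $\Pi$ differ by a character of $\G$. The character is trivial because $\G$ is perfect.
\end{proof}

\section{Multiplicative Chaos and Two-Sided Quasi-Invariance}\label{sec:chaos}

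We show that $\varphi$ can be shifted by a smooth function of its own chaos homeomorphism without changing the measure class.

{\bf Outline of the section.}
Subsection \ref{subsec:gmc} recalls the chaos measure. Subsection \ref{subsec:diff} proves that $t_\varphi$ is differentiable along $\CM$, with Hilbert--Schmidt derivative. Subsection \ref{subsec:two} deduces Theorem \ref{thm:measure}.

\subsection{The Chaos Measure}\label{subsec:gmc}

Write $\varphi^{N}$ for the $N$th Fourier partial sum of $\varphi$, and put
\[
\mu_{\varphi,N}=\exp\Bigl(\gamma\varphi^{N}-\frac{\gamma^2}2\sum_{n\leq N}\frac1n\Bigr)\frac{dx}{2\pi}.
\]
We use three known facts, valid for $0<\gamma<\sqrt2$.

\begin{itemize}
\item[(C1)] Almost surely $\mu_{\varphi,N}$ converges weakly to a measure $\mu_\varphi$ of full support. For every arc $I$ we have $\mu_{\varphi,N}(I)=\EE[\mu_\varphi(I)\mid\varphi^N]$.
\item[(C2)] The total mass $M(\varphi)=\mu_\varphi(\TT)$ satisfies $\EE M^q<\infty$ for all real $q<2/\gamma^2$. For $1<q<2/\gamma^2$,
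\[
\EE\,\mu_\varphi(I)^q\leq C_q|I|^{\zeta(q)},\qquad\zeta(q)=1+(q-1)\Bigl(1-\frac{\gamma^2q}2\Bigr).
\]
\item[(C3)] Put $\mu_\psi=e^{\gamma\m(\psi)}\mu_{[\psi]}$. For each $g\in\G$, almost surely $\mu_{\varphi\cdot_0g}(I)=\mu_\varphi(g(I))$ for all arcs $I$.
\end{itemize}
For (C1) and (C2) see \cite{Kah85,AJKS11,RV14,Ber17}. Fact (C3) is the coordinate change rule of \cite{DS11}. It is proved on the circle in \cite{FS25}, where the field, $\gamma$ and $Q$ are each $\sqrt2$ times ours.

We need a version of $\mu_\varphi$ that is compatible with all shifts by $\CM$ simultaneously.

\begin{definition}
Let $0<a<1$. A measure $\sigma$ on $\TT$ is \emph{$(a,C)$-regular} if $\sigma(I)\leq C|I|^a$ for every arc $I$. Let $W_0$ be the Borel set of those $\varphi\in W$ for which the $\mu_{\varphi,N}$ are $(a,C)$-regular, for some $a,C$ independent of $N$, and converge weakly to a measure $\mu_\varphi$ of full support.
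\end{definition}

For $\varphi\in W_0$ the limit is again regular, so $t_\varphi$ is a homeomorphism of $\R$.

\begin{lemma}
$\PP(W_0)=1$.
\end{lemma}

\begin{proof}
Fix $1<q<2/\gamma^2$ and $a\in(0,1)$ with $aq<\zeta(q)-1$. By (C1), (C2) and Doob's inequality,
\[
\EE\sum_{I\text{ dyadic}}|I|^{-aq}\sup_N\mu_{\varphi,N}(I)^q\leq C\sum_{n\geq0}2^{n(1+aq-\zeta(q))}<\infty .
\]
Every arc is covered by two dyadic arcs of comparable length, so the lemma follows.
\end{proof}

\subsection{Differentiability Along the Cameron--Martin Space}\label{subsec:diff}

The next estimates are special cases of the trace inequalities of potential theory \cite{AH96}.

\begin{lemma}\label{lem:trace}
Let $\sigma$ be $(a,C)$-regular and let $u$ be a trigonometric polynomial.
\begin{enumerate}
\item If $r>(1-a)/2$, then $\norm u_{L^2(\sigma)}\leq C'\norm u_{H^r}$.
\item If $u\in\CM$ and $q\geq2$, then $\norm u_{L^q(\sigma)}\leq C'\sqrt q\,\norm u_{\CM}$.
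\end{enumerate}
The constants depend only on $a,C$ and, in (1), on $r$.
\end{lemma}

\begin{proof}
Suppose $u$ has degree at most $N$, and divide $\TT$ into $N$ equal arcs. On each arc,
\[
\sup_I|u|^2\leq|I|^{-1}\int_I|u|^2+2\int_I|uu'|.
\]
Since $\norm{u'}_{L^2}\leq N\norm u_{L^2}$, summation gives $\norm u^2_{L^2(\sigma)}\leq C'N^{1-a}\norm u^2_{L^2}$.

Apply this to the blocks $u^{(l)}$ of $u$ with frequencies $2^l\leq|n|<2^{l+1}$. Summing over $l$ proves (1). We also obtain
\[
\norm{u^{(l)}}_{L^2(\sigma)}\leq C'2^{-al/2}\norm{u^{(l)}}_{\CM},
\qquad\text{while}\qquad
\norm{u^{(l)}}_\infty\leq C'\norm{u^{(l)}}_{\CM}.
\]
Therefore $\norm{u^{(l)}}_{L^q(\sigma)}\leq C'2^{-al/q}\norm{u^{(l)}}_{\CM}$. Now (2) follows from the Cauchy--Schwarz inequality, since $\sum_l2^{-2al/q}=O(q/a)$.
\end{proof}

Each $u\in\CM$ thus defines an element of every $L^q(\sigma)$, $q<\infty$. If $u$ is continuous, this element is $u$ itself, as one sees from Fej\'er means. By H\"older's inequality, the $n$-fold product $\CM^n\to L^2(\sigma)$ has norm at most $(C'\sqrt{2n})^n$. It follows that
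\begin{equation}\label{eq:exp}
\CM\longrightarrow L^2(\sigma),\qquad u\longmapsto e^{\gamma u},
\end{equation}
is given by an everywhere convergent power series. On each ball it is bounded and Lipschitz, with constants depending on $\sigma$ only through $a$ and $C$.

\begin{lemma}\label{lem:shift}
If $\varphi\in W_0$ and $u\in\CM$, then $\varphi+u\in W_0$ and $\mu_{\varphi+u}=e^{\gamma u}\mu_\varphi$.
\end{lemma}

\begin{proof}
We have $\mu_{\varphi+u,N}=e^{\gamma u^N}\mu_{\varphi,N}$. By the bound on \eqref{eq:exp} and the Cauchy--Schwarz inequality, these measures are uniformly regular with exponent $a/2$.

If $u$ is a trigonometric polynomial, they clearly converge to $e^{\gamma u}\mu_\varphi$. In general, replace $u$ by $u^l$. By the Lipschitz bound on \eqref{eq:exp}, this changes each of these measures, and also $e^{\gamma u}\mu_\varphi$, by $O(\norm{u-u^l}_{\CM})$ in total variation, uniformly in $N$. Convergence follows. The limit has full support because its density is positive $\mu_\varphi$-almost everywhere.
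\end{proof}

\begin{definition}
A Borel map $z:W\to\CM$ is \emph{$\CM$-$C^1$} if, for every $\varphi\in W$, the map $u\mapsto z(\varphi+u)$ is Fr\'echet differentiable on $\CM$ and its derivative is a continuous map into the Hilbert--Schmidt operators. We write $Dz(\varphi)$ for the derivative at $u=0$.
\end{definition}

\begin{proposition}\label{prop:HC1}
Let $\Psi\in C^\infty(\TT,\R)$ and $b\in\R$. Define
\[
z(\varphi)=[\Psi\circ t_\varphi+b(t_\varphi-x)]\quad\text{for }\varphi\in W_0,
\]
and $z=0$ off $W_0$. Then $z$ is $\CM$-$C^1$. Its values, and the vectors $Dz(\varphi)e$ for $e\in\CM$, are continuous functions.
\end{proposition}

\begin{proof}
The set $W_0$ is invariant under $\CM$, so we may fix $\varphi\in W_0$. Let $a$ be its regularity exponent, and choose $(1-a)/2<r<1/2$. By the dual of Lemma \ref{lem:trace}(1), the map $F\mapsto F\mu_\varphi$ is bounded from $L^2(\mu_\varphi)$ to $H^{-r}$. By \eqref{eq:exp} and Lemma \ref{lem:shift}, the probability measure
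\[
\sigma_u=\mu_{\varphi+u}/M(\varphi+u)
\]
is therefore a smooth $H^{-r}$-valued function of $u\in\CM$. Hence $y(u)=t_{\varphi+u}-x$ is a smooth $H^{1-r}$-valued function, and
\begin{equation}\label{eq:Dy}
\bigl(Dy(u)e\bigr)'=2\pi\gamma\Bigl(e-\int e\,d\sigma_u\Bigr)\sigma_u,\qquad e\in\CM .
\end{equation}

We claim that $Dy(u):\CM\to H^{1/2}$ is Hilbert--Schmidt and is continuous in $u$ for the Hilbert--Schmidt norm. For $\sigma\in H^{-r}$, let $B_\sigma e$ be the mean-zero primitive of $[e\sigma]$. In the normalized Fourier basis of $\CM\otimes\CC$, the entries of $B_\sigma$ have modulus $|\widehat\sigma(m-n)|/\sqrt{|mn|}$, where $\widehat\sigma$ denotes the Fourier coefficients. Since
\[
\sum_{\substack{m-n=l\\ mn\neq0}}\frac1{|mn|}\leq C\,\frac{\log(2+|l|)}{1+|l|}\leq C'(1+|l|)^{-2r},
\]
we get $\norm{B_\sigma}_{\mathrm{HS}}\leq C\norm\sigma_{H^{-r}}$. By \eqref{eq:Dy}, the difference $Dy(u)-2\pi\gamma B_{\sigma_u}$ has rank at most two. It is continuous in operator norm, hence in Hilbert--Schmidt norm. This proves the claim.

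As $1/2<1-r<1$, the space $H^{1-r}$ is a Banach algebra of continuous functions, and it acts boundedly on $H^{1/2}$ by multiplication. For real $y$, the difference-quotient form of the norm gives
\[
\norm{e^{iny}}_{H^{1-r}}\leq C\bigl(1+|n|\,\norm y_{H^{1-r}}\bigr).
\]
Expanding $\Psi$ in its Fourier series, we see that $y\mapsto\Psi(x+y)$ is $C^1$ on real $H^{1-r}$, and the same holds for $\Psi'$. So $u\mapsto z(\varphi+u)$ is differentiable, with derivative
\[
e\longmapsto\bigl[(\Psi'\circ t_{\varphi+u}+b)\,Dy(u)e\bigr].
\]
The proposition now follows from the claim.
\end{proof}

\subsection{The Two Commuting Actions}\label{subsec:two}

We apply the nonlinear Cameron--Martin theorem of Ramer \cite{Ram74}, in the form due to Kusuoka.

\begin{theorem}[{\cite{Kus82}; see also \cite[Chapter 3]{UZ00}}]\label{thm:kusuoka}
Let $z:W\to\CM$ be $\CM$-$C^1$. Suppose that $\varphi\mapsto\varphi+z(\varphi)$ is a bijection of $W$ and that $1+Dz(\varphi)$ is invertible for every $\varphi$. Then this bijection is nonsingular.
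\end{theorem}

Put $\Omega=\R\times W_0$ and $\nu=d\theta\otimes\PP$. For $\omega=(\theta,\varphi)$ write $t_\omega=\theta+t_\varphi$. For $f,g\in\G$ define
\begin{equation}\label{eq:twoactions}
f\cdot\omega=\bigl(f(\theta),\ \varphi+\gamma^{-1}[\log f'\circ t_\omega]\bigr),\qquad
\omega\cdot g=\bigl(t_\omega(g(0)),\ \alpha_g^0\varphi\bigr).
\end{equation}
The first formula makes sense on all of $\Omega$. The second is used on the conull set $\Omega_g$ where $\alpha_g^0\varphi\in W_0$ and (C3) holds. There we have $t_{\omega\cdot g}=t_\omega\circ g$.

\begin{proposition}\label{prop:two}
The first formula in \eqref{eq:twoactions} is a left action, and $t_{f\cdot\omega}=f\circ t_\omega$. It preserves $\Omega_g$, and $(f\cdot\omega)\cdot g=f\cdot(\omega\cdot g)$ on $\Omega_g$. Both maps in \eqref{eq:twoactions} preserve the measure class of $\nu$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:shift}, the chaos measure of $f\cdot\omega$ is proportional to $f'(t_\omega)\,dt_\omega=d(f\circ t_\omega)$. Hence $t_{f\cdot\omega}=f\circ t_\omega$. The chain rule for $\log f'$ then shows that we have an action.

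Lemma \ref{lem:shift} also shows that the conditions defining $\Omega_g$ are preserved when a continuous element of $\CM$ is added to $\varphi$. On $\Omega_g$, both $(f\cdot\omega)\cdot g$ and $f\cdot(\omega\cdot g)$ are equal to
\[
\Bigl(f(t_\omega(g(0))),\ \bigl[\varphi\circ g+Q\log g'+\gamma^{-1}\log f'\circ t_\omega\circ g\bigr]\Bigr).
\]

The map $\omega\mapsto\omega\cdot g$ translates $\theta$ over the nonsingular map $\alpha_g^0$, so it preserves the class of $\nu$.

For the left action, fix $\theta$. The second component of $f\cdot\omega$ is $\varphi+z(\varphi)$, with $z$ as in Proposition \ref{prop:HC1} for $\Psi=\gamma^{-1}\log f'(\theta+\cdot)$ and $b=0$. It has an inverse of the same form, obtained by replacing $(f,\theta)$ with $(f^{-1},f(\theta))$. By the chain rule on $\varphi+\CM$, the operator $1+Dz(\varphi)$ is invertible. So Theorem \ref{thm:kusuoka} applies for every $\theta$. As $f$ preserves the Lebesgue class, Fubini's theorem finishes the proof.
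\end{proof}

Theorem \ref{thm:measure} follows by pushing $\nu$ forward under $\omega\mapsto t_\omega$.

\section{The Berezin--Repka Formula}\label{sec:repka}

We now compare the Gaussian model with the action by precomposition.

\begin{definition}\label{def:rho}
For $j\in\R$, the \emph{quasi-regular representation} of $\G$ on $L^2(\PP)$ is
\[
\rho_j(g)=e^{ij\,t_\varphi(g(0))}\,\K[\alpha_g^0].
\]
Apart from the density factor, this is the substitution $\omega\mapsto\omega\cdot g$ in the function $e^{ij\theta}F(\varphi)$.
\end{definition}

{\bf Outline of the section.}
Subsection \ref{subsec:winding} conjugates the action $\alpha^w$ to $\alpha^0$. Subsection \ref{subsec:intertwiner} writes down the intertwiner for $h,h'\geq(c-1)/24$. Subsection \ref{subsec:small} reaches smaller weights by analytic continuation.

\subsection{Removing the Winding}\label{subsec:winding}

The parameter $w$ is the slope of the multivalued field $\varphi+wx$. We replace $wx$ by $wt_\varphi$, which transforms covariantly.

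\begin{proposition}\label{prop:winding}
For every $w\in\R$, the map
\[
\Theta_w\varphi=\varphi+w[t_\varphi-x]
\]
is a nonsingular bijection of $W_0$.
\end{proposition}

\begin{proof}
We may assume $\lambda=\gamma w\neq0$. Given $\psi\in W_0$, lift $\mu_\psi$ periodically to $\R$ and put
\[
\tau(x)=\frac1\lambda\log\int_x^{x+2\pi}e^{\lambda y}\,d\mu_\psi(y).
\]
Then $\tau-x$ is continuous and periodic, and
\begin{equation}\label{eq:dtau}
d\tau=\frac{e^{2\pi\lambda}-1}\lambda\,e^{-\lambda(\tau-x)}\,d\mu_\psi .
\end{equation}
The density in \eqref{eq:dtau} is bounded and positive. So $[\tau-x]\in\CM$, by the dual of Lemma \ref{lem:trace}(1).

Set $\varphi=\psi-w[\tau-x]$. By Lemma \ref{lem:shift}, $\mu_\varphi$ is proportional to $d\tau$. Thus $t_\varphi=\tau-\tau(0)$ and $\Theta_w\varphi=\psi$. Conversely, suppose $\psi=\Theta_w\varphi$. Then $e^{\lambda x}d\mu_\psi$ is proportional to $e^{\lambda t_\varphi}dt_\varphi$, so $\tau-t_\varphi$ is constant and $\varphi=\psi-w[\tau-x]$. Hence $\Theta_w$ is bijective.

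By Proposition \ref{prop:HC1}, the derivative of $\Theta_w$ is the identity plus a compact operator. Let $e\in\CM$ lie in its kernel. Then $e$ is continuous, and \eqref{eq:Dy} gives
\[
de=-\lambda(e-e_*)\,dt_\varphi
\]
for a constant $e_*$. Therefore $e^{\lambda t_\varphi}(e-e_*)$ is constant on $\R$. Periodicity of $e$ forces $e=e_*$, and then $e=0$ because its mean is zero. So the derivative is invertible, and Theorem \ref{thm:kusuoka} applies.
\end{proof}

\subsection{The Intertwiner}\label{subsec:intertwiner}

\begin{theorem}\label{thm:intertwiner}
For $w,k\in\R$, the unitary operator
\begin{equation}
A_{w,k}=M^{-ik/\gamma}\,e^{iwk\,\m(t_\varphi-x)}\,\K[\Theta_w]
\end{equation}
satisfies $A_{w,k}U^{w,k}(g)=\rho_{wk}(g)A_{w,k}$ for all $g\in\G$.
\end{theorem}

\begin{proof}
For $\omega=(\theta,\varphi)$ put
\[
\psi_\omega=\varphi-\gamma^{-1}\log M(\varphi)+w(t_\omega-x).
\]
Among the fields differing from $\varphi$ by a constant, $\varphi-\gamma^{-1}\log M(\varphi)$ is the only one whose chaos has mass one. By (C3), this normalization is preserved by $\psi\mapsto\psi\cdot_0g$. Also
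\[
t_{\omega\cdot g}-x=(t_\omega-x)\circ g+(g-x).
\]
Together these give
\begin{equation}\label{eq:equivariant}
\psi_{\omega\cdot g}=\psi_\omega\cdot_wg\qquad\text{on }\Omega_g .
\end{equation}

We have $[\psi_\omega]=\Theta_w\varphi$. In the notation \eqref{eq:extend},
\[
\widetilde F(\psi_\omega)=e^{iwk\theta}\,M^{-ik/\gamma}\,e^{iwk\,\m(t_\varphi-x)}\,F(\Theta_w\varphi).
\]
So \eqref{eq:equivariant} is the required identity, apart from the density factors. These agree as well, because the mean-zero part of \eqref{eq:equivariant} reads $\Theta_w\alpha_g^0=\alpha_g^w\Theta_w$.
\end{proof}

With Proposition \ref{prop:model}, this proves Theorem \ref{thm:repka} for $h,h'\geq(c-1)/24$.

\subsection{Continuation to Smaller Weights}\label{subsec:small}

Take $w=0$ and write $k=i\gamma z$. For imaginary $z$, the operator $A_{0,k}$ is multiplication by $M^z$, and both weights are equal to
\[
h(z)=\frac{Q^2-\gamma^2z^2}4 .
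\]
By (C2), for each $P\in\mathcal P$ the map $z\mapsto M^zP$ is a holomorphic $L^2(\PP)$-valued function on the strip $|\mathrm{Re}\,z|<\gamma^{-2}$. As $s$ runs over $[0,\gamma^{-2})$, the weight $h(s)$ runs over $(h_*(c),(c-1)/24]$.

Put
\[
\Phi_{c,h}(g)=|\langle v_{c,h},\pi_{c,h}(g)v_{c,h}\rangle|^2=\langle\vv,\Pi(c,h;c,h)(g)\vv\rangle .
\]

\begin{lemma}\label{lem:spherical}
For real $|s|<\gamma^{-2}$ we have $\Phi_{c,h(s)}(g)=\langle M^{-s},\rho_0(g)M^s\rangle$.
\end{lemma}

\begin{proof}
Fix $g$. By \eqref{eq:cartan},
\[
\Phi_{c,h_1}(g)\,\Phi_{c,h_2}(g)=\Phi_{2c,h_1+h_2}(g)=\Phi_{c,(h_1+h_2)/2}(g)^2 .
\]
If $\Phi_{c,h}(g)$ vanishes for one $h>0$, this identity shows that it vanishes for all $h>0$. Otherwise $\log\Phi_{c,h}(g)$ is midpoint affine and bounded above on $(0,\infty)$, hence affine. In both cases $h\mapsto\Phi_{c,h}(g)$ extends from $(0,\infty)$ to an entire function.

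Theorem \ref{thm:intertwiner} gives
\[
\Phi_{c,h(z)}(g)=\EE\bigl[M^{-z}\,\rho_0(g)M^z\bigr]
\]
for imaginary $z$. Both sides are holomorphic on the strip, so they agree there.
\end{proof}

\begin{lemma}\label{lem:Mcyclic}
For real $|s|<\gamma^{-2}$, the vector $M^s$ is cyclic for $\rho_0$.
\end{lemma}

\begin{proof}
The generators $\LL_n$ of $U^{0,k}$ act on $\mathcal P$ and are polynomial in $k$, by \eqref{eq:fock}. Denote their values at $k=i\gamma z$ by $\LL_n(z)$, for $z\in\CC$. They satisfy the Virasoro relations with central charge zero.

At $z=s$, each of the two algebraic Fock factors has central charge $c>1$ and a vacuum of weight $h(s)>0$. Comparing graded dimensions, each is the irreducible Verma module. By Lemma \ref{lem:cyclic}, the $\LL_n(s)$ generate $\mathcal P$ from $1$.

For a real trigonometric polynomial $f$ and $l\geq0$, put
\[
P_{f,l}(z)=\Bigl(\sum_nf_n\LL_n(z)\Bigr)^l1\in\mathcal P .
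\]
By polarization and the Poincar\'e--Birkhoff--Witt theorem, the $P_{f,l}(s)$ span $\mathcal P$. Let $B$ be the self-adjoint generator of $r\mapsto\rho_0(\Exp rf)$, and let $E_N$ be its spectral projection for $[-N,N]$. For imaginary $z$, Theorem \ref{thm:intertwiner} gives
\[
B^lE_NM^z=E_N\bigl(M^zP_{f,l}(z)\bigr).
\]
Both sides are holomorphic on the strip, so the identity holds at $z=s$. There the left side lies in the closed invariant subspace generated by $M^s$. Letting $N\to\infty$, we see that this subspace contains $M^s\mathcal P$.

Finally, let $F\in L^2$ be orthogonal to $M^s\mathcal P$. By (C2), $\overline FM^s\in L^{1+\varepsilon}$ for some $\varepsilon>0$. This function annihilates $\mathcal P$, which is dense in $L^q(\PP)$ for every finite $q$. Hence $F=0$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:repka}]
Let $h=h'=h(s)$ with $0\leq s<\gamma^{-2}$. Put $\xi=M^s$, $\eta=M^{-s}$ and $\Phi=\Phi_{c,h}$. Extend $\rho_0$ and $\Phi$ linearly to the group algebra. Since $\Phi$ is positive definite, Lemma \ref{lem:spherical} gives
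\[
\langle\rho_0(b)\eta,\rho_0(a)\xi\rangle=\Phi(b^*a)=\langle\rho_0(b)\xi,\rho_0(a)\eta\rangle .
\]
By Lemma \ref{lem:Mcyclic}, the rule $\rho_0(a)\xi\mapsto\rho_0(a)\eta$ is therefore a well-defined nonnegative symmetric operator with dense domain and dense range. It commutes with $\rho_0(\G)$, and so does its Friedrichs extension $\Delta$.

The vector $\xi_0=\Delta^{1/2}\xi$ satisfies
\[
\langle\xi_0,\rho_0(g)\xi_0\rangle=\langle\eta,\rho_0(g)\xi\rangle=\Phi(g).
\]
It is cyclic, because the vectors $\rho_0(a)\xi$ form a core for $\Delta^{1/2}$, which has dense range. So $\xi_0$ and $\vv$ are cyclic vectors with the same positive definite function. Hence $\Pi(c,h;c,h)\cong\rho_0$.
\end{proof}

\section{The Commutant}\label{sec:commutant}

We use postcomposition by M\"obius transformations to decompose $\rho_j$.

{\bf Outline of the section.}
Subsection \ref{subsec:induction} treats equal central charges. Subsection \ref{subsec:monotone} passes to larger parameters and completes the proof of Theorem \ref{thm:reducible}. Subsection \ref{subsec:further} collects the remaining questions.

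\subsection{Induction from the M\"obius Group}\label{subsec:induction}

Realize $I_j$ by right translations on the space $\mathcal I_j$ of functions on $S$ that transform by $e^{ij\theta}$ under left multiplication by $R$ and are square integrable over the hyperbolic plane $R\backslash S$.

\begin{proposition}\label{prop:induction}
There are a probability space $(\mathcal Y,\kappa)$ and an identification $L^2(\PP)=L^2(\mathcal Y,\kappa;\mathcal I_j)$ in which
\begin{equation}\label{eq:induced}
(\rho_j(g)F)(y)=\Bigl(\frac{d\kappa(y\cdot g)}{d\kappa(y)}\Bigr)^{1/2}I_j\bigl(b(y,g)\bigr)F(y\cdot g).
\end{equation}
Here $y\mapsto y\cdot g$ preserves the class of $\kappa$, and $b(y,g)\in S$. Consequently the commutant of $\rho_j$ contains a copy of the commutant of $I_j$, and it is infinite-dimensional.
\end{proposition}

\begin{proof}
The group $S$ acts simply transitively on triples $x_0<x_1<x_2<x_0+2\pi$. Let $\mathcal Y$ be the set of $\omega\in\Omega$ for which $t_\omega$ fixes $0$, $2\pi/3$ and $4\pi/3$. By Proposition \ref{prop:two}, the map $(s,y)\mapsto s\cdot y$ is a Borel isomorphism $S\times\mathcal Y\to\Omega$.

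Choose a probability measure $\nu'$ equivalent to $\nu$, and let $\kappa$ be its marginal on $\mathcal Y$. Average the translates of $\nu'$ over $S$ against a positive probability density. The result is equivalent to the product of Haar measure and $\kappa$. By Proposition \ref{prop:two} it is also equivalent to $\nu$.

The subgroup $R$ acts on $\Omega$ by translating $\theta$. So $W_0=(R\backslash S)\times\mathcal Y$, and $\PP$ is equivalent to the product of hyperbolic area and $\kappa$. Multiplying $e^{ij\theta}F(\varphi)$ by the square root of the density gives the identification.

For $y\in\mathcal Y\cap\Omega_g$, write its image under $g$ as $(b(y,g),y\cdot g)\in S\times\mathcal Y$. Since the two actions commute, $g$ sends $(s,y)$ to $(s\,b(y,g),y\cdot g)$. Right translations preserve hyperbolic area, so \eqref{eq:induced} follows.

Any operator commuting with $I_j$, applied fibrewise, commutes with \eqref{eq:induced}. Among such operators are the spectral projections of the invariant Laplacian on $\mathcal I_j$. This Laplacian is an unbounded self-adjoint operator, so these projections span an infinite-dimensional space.
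\end{proof}

Together with Theorem \ref{thm:repka}, this proves Theorem \ref{thm:reducible}(1).

\begin{remark}
Formula \eqref{eq:induced} carries the Plancherel decomposition of $I_j$ over to $\rho_j$. In particular, for $c>13$ and $h>h_*(c)$, the conjugation representation is a direct integral of representations of $\Diff$ indexed by the spherical principal series of $PSL_2(\R)$.
\end{remark}

\subsection{Increasing the Parameters}\label{subsec:monotone}

\begin{lemma}\label{lem:monotone}
For $i=0,1$, let $\Pi_i=\Pi(c_i,h_i;c_i',h_i')$ with $c_i,c_i'\geq1$ and $h_i,h_i'\geq0$. There is an injective linear map from the commutant of $\Pi_0$ to the commutant of
\[
\Pi=\Pi(c_0+c_1,h_0+h_1;\,c_0'+c_1',h_0'+h_1').
\]
\end{lemma}

\begin{proof}
Let $\mathcal K_i$ and $\mathcal K$ be the spaces of $\Pi_i$ and $\Pi$, and let $\vv_i\in\mathcal K_i$ be the vector of Lemma \ref{lem:cyclic}. By \eqref{eq:cartan}, $\mathcal K$ is an invariant subspace of $\mathcal K_0\otimes\mathcal K_1$. Send an operator $A$ commuting with $\Pi_0$ to the compression of $A\otimes1$ to $\mathcal K$. This compression commutes with $\Pi$.

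Suppose it is zero. Then $A\vv_0\otimes\vv_1$ is orthogonal to $\mathcal K$. For positive $n_1,\dots,n_r$, the orthogonal projection onto $\HH_{c_0,h_0}\otimes v_{c_1,h_1}$ sends
\[
L_{-n_1}\cdots L_{-n_r}(v_{c_0,h_0}\otimes v_{c_1,h_1})
\quad\text{to}\quad
(L_{-n_1}\cdots L_{-n_r}v_{c_0,h_0})\otimes v_{c_1,h_1}.
\]
The same holds for the conjugate factor. So the projection of $\mathcal K$ to $\mathcal K_0\otimes\vv_1$ has dense range, and $A\vv_0=0$. Since $\vv_0$ is cyclic, $A=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reducible}(2)]
Put $h_0=\min(h,h')>h_*(c_0)$. By part (1), the commutant of $\Pi_0=\Pi(c_0,h_0;c_0,h_0)$ is infinite-dimensional. Apply Lemma \ref{lem:monotone} with
\[
\Pi_1=\Pi(c-c_0,\,h-h_0;\ c'-c_0,\,h'-h_0).
\]
For the last assertion of the theorem, take $c_0=\min(c,c')-1$ and use $h_*(c_0)<3/8$.
\end{proof}

\subsection{Further Discussions}\label{subsec:further}

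Our two bounds come from properties of the chaos measure. The condition $c>13$ is the subcritical range $\gamma<\sqrt2$. The condition $h(s)>h_*(c)$ is the range in which $M^{s}$ is square integrable. We have not shown that either bound is necessary for reducibility. In particular, the conjugation representation with $h>0$ is not settled here when $c\leq13$, or when $c>13$ and $h\leq h_*(c)$.

Two questions also remain inside the range of Theorem \ref{thm:repka}. Proposition \ref{prop:invariants} recovers $j$ only modulo $\Z$, and we do not know whether $\rho_j\cong\rho_{j+1}$. Nor do we know whether the representations obtained from \eqref{eq:induced}, by replacing $I_j$ with an irreducible representation of $S$, are irreducible.

\end{document}
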